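# MEAN CONVEXITY, HYPERBOLIC ISOPERIMETRY AND BEST CONSTANTS IN HARDY–SOBOLEV AND HARDY–MORREY INEQUALITIES

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $d$ be the distance to the complement of an open set $\Omega\subsetneq\mathbb R^n$. We prove that $d$ is superharmonic if and only if the metric $d^{-2}|dx|^2$ satisfies the sharp isoperimetric inequality of hyperbolic space. This provides a symmetrization for Hardy inequalities on all weakly mean convex sets. In particular, the Sobolev, Moser and Morrey improvements of the scale invariant Hardy inequality have the same best constants on every such set as on a half-space. The proof uses a transport map built along the normal rays of $d$.

# Contents

1. Introduction
2. Notation and preliminary lemmas
3. The transport field
4. The isoperimetric inequalities
5. The Hardy–Sobolev and Hardy–Morrey inequalities
6. Optimality of the constants and of the hypothesis

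# 1 Introduction

Let $n\ge2$, let $\Omega\subsetneq\mathbb R^n$ be open and nonempty, and put $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. We call $\Omega$ *weakly mean convex* if $-\Delta d\ge0$ in $\Omega$ in the sense of distributions. For a $C^2$ domain this means that the boundary has nonnegative mean curvature; see [LLL], [Ps2]. On such a set Hardy's inequality reads

$$I_\alpha[u]:=\int_\Omega\frac{|\nabla u|^p}{d^{\alpha-p}}\,dx-\Big(\frac{\alpha-1}{p}\Big)^p\int_\Omega\frac{|u|^p}{d^\alpha}\,dx\ge0,\qquad u\in C_c^\infty(\Omega),\tag{1.1}$$

for $p\ge1$ and $\alpha>1$. The choice $\alpha=p$ is the classical one. The choice $\alpha=n$ is the one invariant under dilations.

The improvements of Hardy's inequality with a point singularity in [BV] and [FT] raised the question of what a sharp Hardy difference controls. For $p>n$, Psaradakis [Ps1] showed that it controls the supremum norm and, up to an optimal logarithm, Morrey's Hölder seminorm. The corresponding results for the distance to the boundary are as follows.

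- For $p<n$, a Sobolev remainder was found by Maz'ya [Mz] on the half-space when $p=2$, and in [FMT] on smooth mean convex domains when $p\ge2$. Frank and Loss [FL] obtained a constant independent of the domain on convex sets. Their result was recently extended to $1<p<2$ in [BKS].
- For $p>n$, a Morrey remainder was obtained in [FP].
- For $p=n$, the Hardy–Moser–Trudinger inequality was proved on the ball in [WY] and [Ng], and on planar convex domains in [LY]. It is conjectured in [Ng] for bounded convex domains in all dimensions.

On general domains, the known arguments identify the right norm but not the best constant. Without the Hardy term, best constants come from the isoperimetric inequality and symmetrization. With it, Schwarz symmetrization is of no use, an obstacle also met in [Ps1]. We show that a sharp symmetrization exists nonetheless, with hyperbolic space as its target.

For a set of finite perimeter $E\Subset\Omega$ write

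$$P_a(E)=\int_{\partial^*E}d^{-a}\,d\mathcal H^{n-1},\qquad V_a(E)=\int_Ed^{-a}\,dx .$$

Thus $P_{n-1}$ and $V_n$ are perimeter and volume in the quasihyperbolic metric $d^{-2}|dx|^2$. On $\mathbb R^n_+=\{x_n>0\}$ this metric is that of hyperbolic space $\mathbb H^n$. With $\omega_n$ the volume of the Euclidean unit ball, the isoperimetric profile $\mathcal I$ of $\mathbb H^n$ is given by

$$\mathcal I\Big(n\omega_n\int_0^R\sinh^{n-1}r\,dr\Big)=n\omega_n\sinh^{n-1}R .$$

Our main result is the following.

**Theorem A** *A nonempty open set $\Omega\subsetneq\mathbb R^n$, $n\ge2$, is weakly mean convex if and only if*

$$P_{n-1}(E)\ge\mathcal I\big(V_n(E)\big)\tag{1.2}$$

*for every set of finite perimeter $E\Subset\Omega$.*

The weaker bound $P_{n-1}\ge(n-1)V_n$ is (1.1) for $p=1$, $\alpha=n$. Inequality (1.2) is its exact nonlinear form.

For convex $\Omega$ the quasihyperbolic metric has curvature at most $-1$ in a weak sense. That case of (1.2) therefore belongs with the generalized Cartan–Hadamard inequality, proved in [Bo] for $n=2$, in [Kl] for $n=3$, and recently in [OA] for all $n$. The mean convex case is of a different nature. Such a set need not be simply connected. Moreover, some sectional curvatures exceed $-1$ near every boundary point with a negative principal curvature.

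For $u\in C_c^\infty(\Omega)$, let $u^\star$ be the radially nonincreasing function on $\mathbb H^n$, centered at $e_n$, whose distribution function is that of $|u|$ with respect to $d^{-n}dx$. For $p<q\le\infty$ let $S_{p,q}(\Omega)$ be the largest constant such that

$$I_n[u]\ge S_{p,q}(\Omega)\,\|u\|^p_{L^q(\Omega,\,d^{-n}dx)},\qquad u\in C_c^\infty(\Omega).$$

**Theorem B** *Let $\Omega$ be weakly mean convex and $1\le p<\infty$. Then for all $u\in C_c^\infty(\Omega)$*

$$\int_\Omega d^{p-n}|\nabla u|^p\,dx\ge\int_{\mathbb R^n_+}x_n^{p-n}|\nabla u^\star|^p\,dx,\tag{1.3}$$

*and $S_{p,q}(\Omega)=S_{p,q}(\mathbb R^n_+)$ for all $p<q\le\infty$. In particular, if $p>n$, the Hardy–Morrey inequality*

$$\int_\Omega d^{p-n}|\nabla u|^p\,dx-\Big(\frac{n-1}{p}\Big)^p\int_\Omega\frac{|u|^p}{d^n}\,dx\ge M_{n,p}\,\sup_\Omega|u|^p\tag{1.4}$$

*holds, and on every such $\Omega$ its best constant is*

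$$M_{n,p}=n\omega_n\inf_f\int_0^\infty\Big(|f'|^p-\Big(\frac{n-1}{p}\Big)^p|f|^p\Big)\sinh^{n-1}r\,dr>0 .$$

*The infimum is over Lipschitz functions with bounded support and $f(0)=1$.*

For $p=n$ the difference $I_n$ is the classical one, and Theorem B yields the conjecture of [Ng] on all bounded weakly mean convex sets (Corollary 5.1). For $p=2$ it shows that the half-space constant is the best Hardy–Sobolev constant for every weight $\alpha\ge n$. For $\alpha=p\ne n$ it gives Sobolev and Morrey remainders with constants depending only on $n$ and $p$ (Corollary 5.2). In this last case we do not obtain best constants, so we do not settle the question of [FL] about the sharp value for $\alpha=p=2<n$.

We deduce (1.2) from an inequality that holds on every open set and for all weights $a\ge n-1$. Since $d$ is locally semiconcave in $\Omega$, the distribution $\Delta d$ is a Radon measure with nonpositive singular part. We write $\Delta_{ac}d$ for the density of its absolutely continuous part. Thus $\Omega$ is weakly mean convex exactly when $\Delta_{ac}d\le0$ a.e.

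**Theorem C** *Let $\Omega\subsetneq\mathbb R^n$ be open, let $a\ge n-1$, and let $E\Subset\Omega$ have finite perimeter and positive measure. Let $B\Subset\mathbb R^n_+$ be a Euclidean ball, of any radius $r$, with $\int_Bx_n^{-a-1}dx=V_{a+1}(E)$. Then*

$$P_a(E)+\frac{a+1-n}{r}V_a(E)+2\int_E\frac{(\Delta_{ac}d)_+}{d^a}\,dx\ \ge\ \int_{\partial B}\frac{d\mathcal H^{n-1}}{x_n^a}+\frac{a+1-n}{r}\int_B\frac{dx}{x_n^a}.\tag{1.5}$$

The proof combines two known ideas. One is the triangular transport of Knothe [Kn] and Gromov [Gr]. The other is Brendle's use of the normal bundle of a hypersurface [Br], in the transport form given by Brendle and Eichmair [BE]. Euclidean transport in the half-space model was used earlier in [Ko] to obtain a non-sharp isoperimetric inequality in $\mathbb H^n$.

We first collapse $E$ along the normal rays onto a level set of $d$, and couple the resulting measure with a measure on the unit ball. We then rearrange monotonically along each ray. Two further ingredients make this sharp.

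1. The normal direction varies from ray to ray, so the density that is finally integrated over the ball has to be rotation invariant. The density that is optimal on the half-space is not. Lemma 2.3 passes from one to the other by a displacement of the normal component. This displacement has a sign, which is the one that mean convexity requires.
2. A fixed point argument removes a term that depends on the unknown position of the normals.

In §2 we prove three lemmas, and in §3 we construct the transport field. Theorem C and inequality (1.2) are proved in §4. The inequalities of Theorem B and the corollaries are in §5. In §6 we show that the constants cannot be improved on any domain, and that (1.2) forces mean convexity.

# 2 Notation and preliminary lemmas

We write $m=n-1$ and denote the open unit ball of $\mathbb R^n$ by $\mathbb B$. In §2–§4 the open set $\Omega$ is arbitrary. Fix $\varepsilon>0$ such that $U=\{d>2\varepsilon\}$ is nonempty.

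Let $\Gamma$ be the set of points $y$ with $d(y)=\varepsilon$ for which $d(y+\varepsilon\nu)=2\varepsilon$ for some unit vector $\nu$. This set is closed. By the triangle inequality, $y-\varepsilon\nu$ is the only point of $\mathbb R^n\setminus\Omega$ nearest to $y$, so $\nu=\nu(y)$ is unique.

Let $y,y'\in\Gamma$ have normals $\nu,\nu'$. Since $d$ is 1-Lipschitz,

$$|y'-y\pm\varepsilon\nu|\ge\varepsilon,\qquad|y'-y\pm\varepsilon(\nu+\nu')|\ge2\varepsilon .$$

Squaring these inequalities gives

$$|(y'-y)\cdot\nu|\le\frac{|y'-y|^2}{2\varepsilon},\qquad|\nu'-\nu|\le\frac{|y'-y|}{\varepsilon}.$$

By Whitney's extension theorem ([St], Ch. VI), some $C^{1,1}$ function vanishes on $\Gamma$ and has gradient $\nu$ there. Hence $\Gamma$ lies in a $C^{1,1}$ hypersurface $M$ whose unit normal extends $\nu$. At almost every $y\in M$, the derivative $A=D\nu(y)$ is a symmetric endomorphism of $T_yM$ and

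$$(y'-y)\cdot\nu(y)=-\tfrac12Av\cdot v+o(|v|^2)\qquad\text{as }M\ni y'\to y,\tag{2.1}$$

where $v$ is the projection of $y'-y$ onto $T_yM$. Put

$$\Psi(y,t)=y+(t-\varepsilon)\nu(y),\qquad L=\mathrm{Id}+(t-\varepsilon)A,\qquad J=\det L .$$

For $y\in\Gamma$ let $\ell(y)=\sup\{t:d(\Psi(y,t))=t\}\in[2\varepsilon,\infty]$. This function is upper semicontinuous.

**Lemma 2.1.** *The map $\Psi$ is a bijection from $\{(y,t):y\in\Gamma,\ 2\varepsilon<t<\ell(y)\}$ onto a subset of full measure of $U$. On this subset $d=t$ and $\nabla d=\nu(y)$. For a.e. $y\in\Gamma$ the matrix $L$ is positive definite for $2\varepsilon<t<\ell(y)$, and $dx=J\,dt\,d\mathcal H^m(y)$.*

*If $\sigma$ is a bounded Borel function on $\Gamma$, then $\operatorname{div}(\sigma(y)\nu(y))$ is a Radon measure on $U$ whose absolutely continuous part has density $\sigma\,\partial_tJ/J$. In particular,*

$$\Delta_{ac}d=\partial_tJ/J=\operatorname{tr}(L^{-1}A).\tag{2.2}$$

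**Proof.** Every $x\in U$ lies on a shortest segment to $\mathbb R^n\setminus\Omega$. So $x=\Psi(y,t)$ with $y\in\Gamma$ and $t=d(x)\le\ell(y)$. If $t<\ell(y)$, then $x$ has a unique nearest point. Hence $y$ is unique, and $d$ is differentiable at $x$ with gradient $\nu(y)$. The set of points $\Psi(y,\ell(y))$ is Lebesgue null, because $\Psi$ is locally Lipschitz and the graph of $\ell$ is null.

For $2\varepsilon<t<\ell(y)$ and $y'\in\Gamma$ we have $|y'-\Psi(y,t)|\ge t-\varepsilon$. This says that $2(t-\varepsilon)(y'-y)\cdot\nu\le|y'-y|^2$. At a density point of $\Gamma$ in $M$ where (2.1) holds, it follows that $L\ge0$ for all such $t$. Since the interval is open, $L>0$. The area formula now gives $dx=J\,dt\,d\mathcal H^m$.

Finally, for $f\in C_c^\infty(U)$, integration by parts in $t$ gives

$$-\int_U\sigma\nu\cdot\nabla f\,dx=\int_\Gamma\int_{2\varepsilon}^{\ell}\sigma f\,\partial_tJ\,dt\,d\mathcal H^m-\int_{\{\ell<\infty\}}\sigma\,(fJ)\big|_{t=\ell}\,d\mathcal H^m .$$

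Both terms define Radon measures, and the last one is carried by a null set. ∎

From now on we identify almost every $x\in U$ with its coordinates $(y,t)$.

Let $\varphi$ be convex and 1-Lipschitz on $\mathbb R^n$. Its restriction to $M$ is semiconvex in $C^{1,1}$ charts. By Alexandrov's theorem ([Vi], Ch. 14), at a.e. $y\in M$ this restriction has a second order expansion, with tangential gradient $W(y)$ and symmetric Hessian $Q(y)$. At such a point $W$ is also differentiable relative to its domain, and $Q$ is the tangential part of $DW$. Every subgradient at $y$ has tangential part $W$, so

$$\partial\varphi(y)=\{W(y)+s\nu(y):\ \sigma_-(y)\le s\le\sigma(y)\}\subset\overline{\mathbb B}\tag{2.3}$$

for Borel functions $\sigma_-\le\sigma$.

**Lemma 2.2.** *For a.e. $y\in\Gamma$ and all $s\in[\sigma_-,\sigma]$ we have $Q+sA\ge0$. The field $Y(y,t)=W(y)+\sigma(y)\nu(y)$ satisfies*

$$\operatorname{div}Y\ge\operatorname{tr}\big[L^{-1}(Q+\sigma A)\big]\qquad\text{in }\mathcal D'(U).\tag{2.4}$$

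*The right-hand side is nonnegative and locally integrable.*

**Proof.** The function $y'\mapsto\varphi(y')-(W+s\nu)\cdot y'$ on $M$ has a minimum at $y$. By (2.1) its Hessian there is $Q+sA$. This proves the first assertion.

Next we show that $\operatorname{div}Y\ge0$. For $0<\kappa<\varepsilon$ the function

$$\Phi_\kappa(x)=\tfrac12|x|^2-\tfrac12(d(x)-\varepsilon-\kappa)_+^2=\sup_{d(x')\le\varepsilon+\kappa}\big(x\cdot x'-\tfrac12|x'|^2\big)$$

is convex, and $\nabla\Phi_\kappa=y+\kappa\nu(y)$ a.e. in $U$. Let $\varphi_\kappa$ be a mollification of $\varphi$ at scale $\kappa^2$. Then

$$\operatorname{div}(\nabla\varphi_\kappa\circ\nabla\Phi_\kappa)\ge0 .$$

Indeed, after mollifying $\Phi_\kappa$ the divergence is the trace of a product of two nonnegative symmetric matrices. Bounded convergence then removes that mollification.

Fix $y$ at which (2.3) holds. The vector $\nabla\varphi_\kappa(y+\kappa\nu)$ is an average of subgradients $\xi\in\partial\varphi(y+\kappa\nu+e)$ with $|e|\le\kappa^2$. Monotonicity of $\partial\varphi$ gives $(\xi-Y)\cdot(\kappa\nu+e)\ge0$, so $\xi\cdot\nu\ge\sigma-2\kappa$. As $\kappa\to0$, every cluster point of such vectors lies in $\partial\varphi(y)$ and has normal component at least $\sigma$. It therefore equals $Y$. Thus $\nabla\varphi_\kappa\circ\nabla\Phi_\kappa\to Y$ boundedly a.e., and $\operatorname{div}Y$ is a nonnegative Radon measure.

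It remains to identify its density. By Lemma 2.1 the field $\widetilde W(y,t)=W(y)=Y-\sigma\nu$ also has a Radon measure as its divergence. Let $x=\Psi(y,t)$, where $t<\ell(y)$, $L>0$, and both $\nu$ and $W$ are differentiable at $y$.

If $x'=\Psi(y',t')\to x$, then $(y',t')\to(y,t)$, because the nearest point of $x$ is unique. The differential of $\Psi$ at $(y,t)$ is invertible and equals $L$ on $T_yM$. Let $\Pi$ be the projection onto $T_yM$. For $x'$ outside a null set we obtain

$$\widetilde W(x')=\widetilde W(x)+DW\,L^{-1}\Pi(x'-x)+o(|x'-x|).$$

So the mollifications of $\operatorname{div}\widetilde W$ converge at $x$ to $\operatorname{tr}(L^{-1}Q)$. They also converge a.e. to the density of that measure. Adding the density $\sigma\operatorname{tr}(L^{-1}A)$ of $\operatorname{div}(\sigma\nu)$ proves the lemma. ∎

The last lemma concerns the target of the transport. Fix $a\ge m$ and put $\gamma=a/m\ge1$, so that $a+\gamma=\gamma n$. For $h>1$, $|z|\le1$ and $\xi\in\overline{\mathbb B}$ define

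$$F(z)=(h+z)^{-a},\qquad c(h)=\int_{\mathbb B}F(\xi_n)\,d\xi,\qquad\rho(\xi)=\frac1{2\pi}\int_0^{2\pi}F\big(\sqrt{1-|\xi|^2}\cos\theta\big)\,d\theta .$$

Given a unit vector $\nu$, write $\xi=W+s\nu$ with $W\perp\nu$, and put $b=\sqrt{1-|W|^2}$.

**Lemma 2.3.** *We have $\int_{\mathbb B}\rho=c(h)$. The equation*

$$\int_{-b}^{Z}F(z)\,dz=\int_{-b}^s\rho(W+\tau\nu)\,d\tau\tag{2.5}$$

*defines $Z=Z_h(\xi,\nu)\in[-b,b]$ as a continuous function of $(h,\xi,\nu)$, and*

$$Z\le s.\tag{2.6}$$

*The function $k_h(\xi,\nu)=\rho(\xi)(h+Z)^{-\gamma}$ satisfies*

$$2^{-\gamma}\big(h^2-1+|\xi|^2\big)^{-\gamma n/2}\le k_h(\xi,\nu)\le(h-1)^{-\gamma n}.\tag{2.7}$$

**Proof.** If $b=0$ then $Z=s=0$, so assume $b>0$. On the sphere $\{\tau^2+z^2+\zeta^2=b^2\}\subset\mathbb R^3$ consider the measure $F(z)\,d\mathcal H^2/(2\pi b)$. By Archimedes' theorem, its $z$-marginal is $F(z)\,dz$ and its $\tau$-marginal is $\rho(W+\tau\nu)\,d\tau$. These have equal mass, so $Z$ is well defined and continuous. Integration in $W$ gives $\int_{\mathbb B}\rho=c(h)$.

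Exchange $\tau$ and $z$ on the set $\{\tau\le s<z\}$. Since $F$ is decreasing,

$$\int_{-b}^sF(z)\,dz-\int_{-b}^s\rho(W+\tau\nu)\,d\tau=\frac1{2\pi b}\int_{\{z\le s<\tau\}}\big(F(z)-F(\tau)\big)\,d\mathcal H^2\ge0 .$$

This is (2.6).

The upper bound in (2.7) is immediate. For the lower bound put

$$\delta(\tau)=\big(h^2-b^2+\tau^2\big)^{1/2}=\big(h^2-1+|W+\tau\nu|^2\big)^{1/2}.$$

The mean of $(h+\lambda\cos\theta)^{-1}$ is $(h^2-\lambda^2)^{-1/2}$. As $a\ge1$, Jensen's inequality gives $\rho(W+\tau\nu)\ge\delta(\tau)^{-a}$.

Suppose $s\ge0$, and substitute $v=\tau+\delta(\tau)$ on $[s,b]$. Then $v\ge\delta$ and $dv/v=d\tau/\delta$, so

$$\int_{h+Z}^{h+b}v^{-a}\,dv=\int_s^b\rho(W+\tau\nu)\,d\tau\ge\int_s^b\delta^{-a}\,d\tau\ge\int_{s+\delta(s)}^{h+b}v^{-a}\,dv .$$

Hence $h+Z\le s+\delta(s)\le2\delta(s)$. The bound $h+Z\le2\delta(s)$ extends to $s<0$, because $Z$ increases with $s$ and $\delta$ is even. Therefore $k_h\ge2^{-\gamma}\delta(s)^{-a-\gamma}$. ∎

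# 3 The transport field

The goal of this section is the following result.

**Proposition 3.1.** *Let $E\Subset U$ be a Borel set of positive measure. There are $h>1$ and a measurable field $X$ on $U$ with $|X|\le1$ such that the function $w=(h+X\cdot\nabla d)/d$ satisfies*

$$\operatorname{div}X\ge n\,w^\gamma\,\mathbf 1_E-2(\Delta_{ac}d)_+\qquad\text{in }\mathcal D'(U),\tag{3.1}$$

$$\int_Ew^\gamma d^{-a}\,dx=c(h).\tag{3.2}$$

The model is the unit ball centered at $he_n$ in $\mathbb R^n_+$, on which $X=x-he_n$ and $w=1$.

We use the Brenier–McCann theorem (see [Vi]). It states that an absolutely continuous finite measure on $\mathbb R^n$ is pushed onto any measure of the same mass by the gradient of a convex function. This gradient is unique almost everywhere with respect to the first measure. We need a version in which the density depends on the map itself.

**Lemma 3.2.** *Let $\mu$ be a nonzero finite measure with compact support $\Gamma_0\subset\Gamma$. There are $h>1$ and a convex Lipschitz function $\psi$ on $\mathbb B$ such that $\nabla\psi\in\Gamma_0$ a.e. and $\nabla\psi$ pushes $k_h\big(\xi,\nu(\nabla\psi(\xi))\big)\,d\xi$ onto $\mu$.*

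**Proof.** Write $|\mu|=\mu(\Gamma_0)$. Since $\gamma n\ge n$, the integral over $\mathbb B$ of the lower bound in (2.7) tends to infinity as $h\downarrow1$. The upper bound tends to zero as $h\to\infty$. So there are $1<h_1<h_2$ such that

$$\int_{\mathbb B}k_{h_1}(\xi,e(\xi))\,d\xi>|\mu|>\int_{\mathbb B}k_{h_2}(\xi,e(\xi))\,d\xi\tag{3.3}$$

for every measurable unit field $e$.

Let $\mathcal K$ be the closed convex set of all $g\in L^1(\mathbb B)$ with $\int g=|\mu|$ and $C^{-1}\le g\le C$. For $g\in\mathcal K$ let $T_g$ be the gradient of a convex function pushing $g\,d\xi$ onto $\mu$. For $h\in[h_1,h_2]$ put $k(\xi)=k_h(\xi,\nu(T_g\xi))$ and

$$\Theta(g,h)=\Big(|\mu|\,k\Big/\!\int k,\ \ \max\Big\{h_1,\min\Big\{h_2,\ h+\int k-|\mu|\Big\}\Big\}\Big).$$

If $C$ is large, (2.7) shows that $\Theta$ maps $\mathcal K\times[h_1,h_2]$ into itself.

The maps $T_g$ take values in the bounded set $\Gamma_0$, so their potentials are uniformly Lipschitz. Every sequence $T_{g_j}$ thus has a subsequence converging a.e. to the gradient of a convex function. If also $g_j\to g$ in $L^1$, the limit pushes $g\,d\xi$ onto $\mu$, so it equals $T_g$. By dominated convergence, $\Theta$ is continuous and has relatively compact range.

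Schauder's theorem gives a fixed point $(g,h)$. If $\int k>|\mu|$ there, then $h=h_2$. If $\int k<|\mu|$, then $h=h_1$. Both contradict (3.3). Hence $\int k=|\mu|$ and $g=k$. ∎

**Proof of Proposition 3.1.**

*Step 1: transport across the rays.* Let $\mu=\mu'\,\mathcal H^m$ on $\Gamma$, where

$$\mu'(y)=\int_{2\varepsilon}^{\ell(y)}\mathbf 1_E\,t^{-\gamma n}J\,dt .$$

This measure is finite, nonzero and compactly supported. Take $h$ and $\psi$ from Lemma 3.2 and set

$$\varphi(x)=\sup_{\xi\in\mathbb B}\big(x\cdot\xi-\psi(\xi)\big).$$

Then $\varphi$ is convex and 1-Lipschitz. For $\xi\in\mathbb B$ we have $\xi\in\partial\varphi(y)$ if and only if $y\in\partial\psi(\xi)$.

We use the notation of Lemma 2.2. Let $\Gamma'\subset\Gamma$ be a Borel set of full measure on which all the almost everywhere statements of §2 hold. Consider

$$\Xi(y,s)=W(y)+s\nu(y),\qquad y\in\Gamma',\quad\sigma_-(y)\le s\le\sigma(y).$$

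This map takes values in $\overline{\mathbb B}$ and is differentiable relative to its domain. Its Jacobian is

$$D(y,s)=\det(Q+sA)\ge0 .$$

It is Lipschitz on each of countably many measurable pieces, so the area formula applies ([Fe], 3.1.8 and 3.2.5).

We have $k_h>0$ and $\mu(\Gamma\setminus\Gamma')=0$. So for a.e. $\xi\in\mathbb B$, the gradient $\nabla\psi(\xi)$ exists and lies in $\Gamma'$. Such a $\xi$ has exactly one preimage $(y,s)$ under $\Xi$, and $y=\nabla\psi(\xi)$. Consequently, for every nonnegative Borel function $G$,

$$\int_{\mathbb B}G(\xi,\nabla\psi(\xi))\,d\xi=\int_{\Gamma'}\int_{\sigma_-}^{\sigma}G(W+s\nu,y)\,D\,ds\,d\mathcal H^m.\tag{3.4}$$

Write $k(y,s)=k_h(W+s\nu,\nu)$. Lemma 3.2 and (3.4) give

$$\mu'(y)=\int_{\sigma_-}^{\sigma}k\,D\,ds\qquad\text{for a.e. }y\in\Gamma.\tag{3.5}$$

*Step 2: transport along the rays.* Fix $y$ satisfying (3.5). If $\mu'(y)>0$, then $D(y,\cdot)$ is a nonzero polynomial, so it is positive on $[\sigma_-,\sigma]$ except at finitely many points. The equation

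$$\int_{\sigma_-}^{s(y,t)}k\,D\,ds=\int_{2\varepsilon}^t\mathbf 1_E\,\tau^{-\gamma n}J\,d\tau\tag{3.6}$$

therefore defines a continuous nondecreasing function $t\mapsto s(y,t)\in[\sigma_-,\sigma]$. If $\mu'(y)=0$, put $s(y,t)=\sigma(y)$. In both cases set

$$z(y,t)=Z_h\big(W+s(y,t)\nu,\ \nu\big),\qquad X=W+z\nu .$$

Then $X$ is measurable, $X\cdot\nabla d=z$, and $|X|\le1$ because $|z|\le b$. The function $z$ is continuous and nondecreasing in $t$. By (2.6),

$$-1\le z\le s\le\sigma\le1.\tag{3.7}$$

Differentiating (2.5) gives $\partial_sZ=\rho\,(h+Z)^a=k\,(h+Z)^{\gamma n}$. Differentiating (3.6) gives $kD\,\partial_ts=\mathbf 1_Et^{-\gamma n}J$ for a.e. $t$. Hence, with $s=s(y,t)$,

$$\partial_tz\,\det\big[L^{-1}(Q+sA)\big]=\mathbf 1_E\,w^{\gamma n}\qquad\text{a.e. in }U.\tag{3.8}$$

On rays with $\mu'(y)=0$, both sides vanish a.e.

By (3.6), the map $t\mapsto s(y,t)$ pushes $\mathbf 1_Et^{-\gamma n}J\,dt$ onto $kD\,ds$. Integrate $(h+z)^\gamma$ against these measures, then integrate in $y$ and use (3.4):

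$$\int_E(h+z)^\gamma d^{-\gamma n}\,dx=\int_{\Gamma'}\int_{\sigma_-}^\sigma\rho(W+s\nu)\,D\,ds\,d\mathcal H^m=\int_{\mathbb B}\rho=c(h).$$

Since $\gamma n-\gamma=a$, this is (3.2).

*Step 3: the divergence.* Write $X=Y-(\sigma-z)\nu$, and let $0\le f\in C_c^\infty(U)$. We integrate by parts on a ray. The boundary term at $t=\ell(y)$ is nonnegative by (3.7), and the Stieltjes measure of $z$ dominates $\partial_tz\,dt$. Thus

$$\int_{2\varepsilon}^{\ell}(\sigma-z)\,\partial_tf\,J\,dt\ge\int_{2\varepsilon}^{\ell}f\,\big[J\,\partial_tz-(\sigma-z)\,\partial_tJ\big]\,dt .$$

Integrating in $y$, adding (2.4) and using (2.2), we get

$$\begin{aligned}\operatorname{div}X&\ge\partial_tz+\operatorname{tr}\big[L^{-1}(Q+\sigma A)\big]-(\sigma-z)\operatorname{tr}(L^{-1}A)\\&=\partial_tz+\operatorname{tr}\big[L^{-1}(Q+sA)\big]-(s-z)\,\Delta_{ac}d .\end{aligned}$$

Since $L>0$ and $Q+sA\ge0$, the $m$ eigenvalues of $L^{-1}(Q+sA)$ are nonnegative. So is $\partial_tz$. By (3.8) and the arithmetic–geometric mean inequality, the sum of these $n$ numbers is at least $nw^\gamma\mathbf 1_E$. Finally, $0\le s-z\le2$ by (3.7), and (3.1) follows. ∎

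# 4 The isoperimetric inequalities

**Proof of Theorem C.** All terms in (1.5) scale alike under dilations, so we may take $r=1$. Choose $\varepsilon$ with $E\Subset U$, and take $h$, $X$ and $w$ from Proposition 3.1.

Let $\chi_j$ be mollifications of $\mathbf 1_E$. By approximation, we may test (3.1) with the Lipschitz function $d^{-a}\chi_j$. Since $|X|\le1$ and $X\cdot\nabla d=dw-h$, this gives

$$\int d^{-a}|\nabla\chi_j|\,dx\ge\int\chi_jd^{-a}\Big[nw^\gamma\mathbf 1_E-aw+\frac{ah}d-2(\Delta_{ac}d)_+\Big]dx .$$

The upper limit of the left side is at most $P_a(E)$. Because $\gamma\ge1$, we have $mw^\gamma\ge m+a(w-1)$, that is,

$$nw^\gamma-aw\ge w^\gamma-(a-m).$$

Letting $j\to\infty$ and using (3.2), we obtain

$$P_a(E)+(a-m)V_a(E)+2\int_Ed^{-a}(\Delta_{ac}d)_+\,dx\ge c(h)+ah\,V_{a+1}(E).\tag{4.1}$$

It remains to eliminate the unknown $h$. After a horizontal translation, $B$ has center $h_0e_n$ with $h_0>1$. Then

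$$c(h_0)=\int_Bx_n^{-a}\,dx,\qquad c'(h_0)=-a\int_Bx_n^{-a-1}\,dx=-aV_{a+1}(E).$$

The function $c$ is convex, so the right side of (4.1) is smallest at $h=h_0$. The divergence theorem for $x_n^{-a}(x-h_0e_n)$ on $B$ gives

$$\int_{\partial B}x_n^{-a}\,d\mathcal H^m=(n-a)\,c(h_0)+ah_0V_{a+1}(E).$$

Hence the minimum value $c(h_0)+ah_0V_{a+1}(E)$ is exactly the right side of (1.5). ∎

**Proof of (1.2) for weakly mean convex $\Omega$.** We may assume $|E|>0$. Hyperbolic balls in $\mathbb R^n_+$ are Euclidean balls. Apply Theorem C with $a=n-1$, taking for $B$ a ball of hyperbolic volume $V_n(E)$. Since $(\Delta_{ac}d)_+=0$, inequality (1.5) becomes (1.2). ∎

# 5 The Hardy–Sobolev and Hardy–Morrey inequalities

In this section $\Omega$ is weakly mean convex. Inequalities for $C_c^\infty$ functions extend by mollification to Lipschitz functions with compact support. For $p>1$ we use the elementary estimate

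$$R(\xi,\eta):=|\xi+\eta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot\eta\ \asymp\ (|\xi|+|\eta|)^{p-2}|\eta|^2,\tag{5.1}$$

in which the constants depend only on $p$.

**Proof of the inequalities in Theorem B.** We follow the usual route from isoperimetry to symmetrization. Let $u^*$ be the nonincreasing rearrangement of $|u|$ on $(0,\infty)$ with respect to $d^{-n}dx$.

Let $0<v<v'$. The set $G=\{u^*(v')<|u|<u^*(v)\}$ has $V_n(G)\le v'-v$. Also $V_n(\{|u|>\tau\})\ge v$ for $\tau<u^*(v)$. The coarea formula, (1.2) and Hölder's inequality give

$$\mathcal I(v)\big(u^*(v)-u^*(v')\big)\le\int_Gd^{1-n}|\nabla u|\,dx\le(v'-v)^{1-1/p}\Big(\int_Gd^{p-n}|\nabla u|^p\,dx\Big)^{1/p}.$$

Thus $u^*$ is locally Lipschitz, $\mathcal I\,|(u^*)'|$ is bounded, and for a.e. $v$

$$\big(\mathcal I(v)\,|(u^*)'(v)|\big)^p\le\frac{d}{dv}\int_{\{|u|>u^*(v)\}}d^{p-n}|\nabla u|^p\,dx .$$

The quantity $\mathcal I(v)|(u^*)'(v)|$ is the hyperbolic length of the gradient of $u^\star$ on the sphere enclosing volume $v$. So $u^\star$ is Lipschitz with compact support, and integration in $v$ gives (1.3).

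Rearrangement preserves the Hardy term in $I_n$ and every $L^q$ norm. Hence $S_{p,q}(\Omega)\ge S_{p,q}(\mathbb R^n_+)$. Taking $\Omega=\mathbb R^n_+$ shows that the latter constant can be computed on radial functions. In particular $S_{p,\infty}(\mathbb R^n_+)=M_{n,p}$.

To see that $M_{n,p}>0$ for $p>n$, put $\lambda=m/p$. Integration by parts gives

$$\int_0^\infty\big(|f'|^p-\lambda^p|f|^p\big)\sinh^mr\,dr=\int_0^\infty\big[R(-\lambda f,f'+\lambda f)+p\lambda^p(\coth r-1)|f|^p\big]\sinh^mr\,dr .$$

As $p>2$, (5.1) bounds this from below by $c\int_0^1(|f'|^p+|f|^p)r^m\,dr$. Since $m<p-1$, Hölder's inequality bounds that integral from below by $c'|f(0)|^p$.

The reverse inequality $S_{p,q}(\Omega)\le S_{p,q}(\mathbb R^n_+)$ is proved in §6. ∎

For $p=n$ put

$$\vartheta=n(n\omega_n)^{1/(n-1)},\qquad\mathcal E(\tau)=\sum_{j\ge n}\frac{\tau^j}{j!}.$$

Nguyen ([Ng], Theorem 1.2) proved the following in the ball model $\{|\zeta|<1\}$ of $\mathbb H^n$. If $0\le\beta<n$, and $v$ is Lipschitz with compact support and $I_n[v]\le1$, then

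$$\int_{\mathbb H^n}\mathcal E\big((1-\beta/n)\,\vartheta\,|v|^{n/(n-1)}\big)\,|\zeta|^{-\beta}\,d\mathrm{vol}\le C(n,\beta).\tag{5.2}$$

**Corollary 5.1.** *Let $p=n$. The number*

$$\sup\Big\{\int_\Omega\mathcal E\big(\vartheta|u|^{n/(n-1)}\big)\frac{dx}{d^n}:\ u\in C_c^\infty(\Omega),\ I_n[u]\le1\Big\}$$

*is finite, and it is the same for all weakly mean convex $\Omega$. If $\Omega$ is also bounded and $0\le\beta<n$, then*

$$\sup_{I_n[u]\le1}\int_\Omega\exp\big((1-\beta/n)\,\vartheta\,|u|^{n/(n-1)}\big)\,|x|^{-\beta}\,dx<\infty .$$

**Proof.** By (1.3), the first supremum is at most that of the half-space, which is finite by (5.2). The reverse inequality is proved in §6.

For the second assertion, use $e^\tau\le C+2\mathcal E(\tau)$ and write $|x|^{-\beta}dx=g\,d^{-n}dx$ with $g=d^n|x|^{-\beta}$. If $0\notin\Omega$, then $d\le|x|$ and $g$ is bounded. If $0\in\Omega$, then $g$ is bounded away from the origin, and near the origin $d^{-n}dx$ is comparable to Lebesgue measure. In both cases $g^\star\le C|\zeta|^{-\beta}$. The Hardy–Littlewood inequality, (1.3) and (5.2) finish the proof. ∎

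We now pass to the other weights in (1.1).

**Corollary 5.2.** *Let $p>1$ and $\alpha>1$. For $u\in C_c^\infty(\Omega)$ put $v=d^{(n-\alpha)/p}u$.*

*(i) We have $I_\alpha[u]\asymp I_n[v]$, with constants depending only on $n,p,\alpha$.*

*(ii) If $p=2$ and $\alpha\ge n$, then $I_\alpha[u]\ge S_{2,q}(\mathbb R^n_+)\,\|v\|^2_{L^q(d^{-n}dx)}$, and the constant is best possible on every $\Omega$.*

*(iii) With $C=C(n,p)$, we have $\|u\|_{L^{np/(n-p)}}\le C\,I_p[u]^{1/p}$ if $p<n$. If $p>n$, then*

$$\sup_\Omega\frac{|u|}{d^{1-n/p}}+\sup_{x\ne x'}\frac{|u(x)-u(x')|}{|x-x'|^{1-n/p}}\le C\,I_p[u]^{1/p}.$$

Part (iii) gives a common derivation of the remainders studied in [FMT], [FL], [BKS] and [FP].

**Proof.** Write $u=d^\lambda g$ with $\lambda=(\alpha-1)/p$, so that $v=d^{m/p}g$. Expanding the gradient gives

$$I_\alpha[u]=\int_\Omega R(\lambda g\nabla d,\ d\,\nabla g)\,\frac{dx}d+\lambda^{p-1}\int_\Omega\nabla d\cdot\nabla|g|^p\,dx.\tag{5.3}$$

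Both terms are nonnegative. The same formula with $m/p$ in place of $\lambda$ gives $I_n[v]$. So (i) follows from (5.1).

If $p=2$, the first term of (5.3) does not depend on $\lambda$. Hence $I_\alpha[u]\ge I_n[v]$ for $\alpha\ge n$, with equality on the half-space. Theorem B gives the inequality in (ii). Its sharpness is proved in §6.

For (iii) take $\alpha=p$. If $p<n$ and $q=np/(n-p)$, then $\|v\|_{L^q(d^{-n}dx)}=\|u\|_{L^q}$. On the half-space the asserted inequality is known, by [FL] for $p\ge2$ and [BKS] for $p<2$. So $S_{p,q}(\mathbb R^n_+)>0$ by (i). Theorem B and (i) then give the inequality on $\Omega$.

If $p>n$, put $N=I_p[u]^{1/p}$. By (i) and (1.4), $|u|\le CNd^{1-n/p}$. Let $r=|x-x'|$. If $d(x)\le4r$, this bound already gives $|u(x)-u(x')|\le CNr^{1-n/p}$. Otherwise $d>2r$ on $B_{2r}(x)$, and (5.1) and (5.3) give

$$\int_{B_{2r}(x)}|\nabla u|^p\le CN^p+C\int_{B_{2r}(x)}\frac{|u|^p}{d^p}\le CN^p\Big(1+\int_{B_{2r}(x)}d^{-n}\Big)\le CN^p .$$

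Morrey's inequality in this ball completes the proof. ∎

# 6 Optimality of the constants and of the hypothesis

We first show that every weakly mean convex set resembles a half-space somewhere at small scales.

**Lemma 6.1.** *Let $\Omega$ be weakly mean convex. After a rigid motion, every compact subset of $\mathbb R^n_+$ lies in $j\Omega$ for all large $j$, and $d_j(x):=j\,d(x/j)\to x_n$ locally uniformly in $\mathbb R^n_+$.*

**Proof.** Pick $x_0\in\Omega$. Choose coordinates so that the origin is a nearest point of the complement and $x_0=d(x_0)e_n$. The functions $d_j$ are 1-Lipschitz and vanish at the origin. They satisfy

$$d_j(x)\ge j|x_0|-|x-jx_0|\to x_n,\qquad d_j(te_n)=t\quad\text{for }0\le t\le j|x_0| .$$

The first relation proves the first assertion. Let $d_\infty$ be a locally uniform limit of a subsequence. Then $d_\infty-x_n$ is nonnegative and superharmonic in $\mathbb R^n_+$, and it vanishes on the axis. By the strong maximum principle it vanishes identically. ∎

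**Completion of the proofs of Theorem B and Corollaries 5.1 and 5.2.** Let $u\in C_c^\infty(\mathbb R^n_+)$. For large $j$ the function $u(j\,\cdot)$ belongs to $C_c^\infty(\Omega)$. The quantities $I_n[u]$, $\|u\|_{L^q(d^{-n}dx)}$ and the first integral in Corollary 5.1 are invariant under dilations. So is the quotient in Corollary 5.2(ii).

By Lemma 6.1, their values at $u(j\,\cdot)$ on $\Omega$ converge to their values at $u$ on $\mathbb R^n_+$. Hence no constant on $\Omega$ is better than the corresponding one on $\mathbb R^n_+$. In Corollary 5.1 one applies this to $\theta u$ with $\theta<1$, and then lets $\theta\uparrow1$. ∎

**Completion of the proof of Theorem A.** Suppose that $\Omega$ is not weakly mean convex. Then $\Delta_{ac}d>0$ on a set of positive measure. By Alexandrov's theorem, $d$ has a second order expansion at some point where its Hessian $H$ has trace $\tau>0$. After a similarity, this point is $e_n$ and

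$$d(x)=x_n+\tfrac12H(x-e_n)\cdot(x-e_n)+o(|x-e_n|^2).$$

Let $E=B_r(e_n)$. Let $P^0$ and $V^0$ be its perimeter and volume in $\mathbb H^n$, so that $P^0=\mathcal I(V^0)$. The mean of $H(x-e_n)\cdot(x-e_n)$ is $\tau r^2/n$ over $\partial E$ and $\tau r^2/(n+2)$ over $E$. Therefore

$$P_{n-1}(E)=P^0\Big(1-\frac{m\tau r^2}{2n}+o(r^2)\Big),\qquad V_n(E)=V^0\Big(1-\frac{n\tau r^2}{2(n+2)}+o(r^2)\Big).$$

Since $v\,\mathcal I'(v)/\mathcal I(v)\to m/n$ as $v\to0$, it follows that

$$P_{n-1}(E)-\mathcal I(V_n(E))=P^0\Big(-\frac{m\tau r^2}{n(n+2)}+o(r^2)\Big).$$

This is negative for small $r$, so (1.2) fails. ∎
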